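\documentclass[a4paper]{article}

\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Aut}{\mathrm{Aut}}

\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}
\title{A Dimension Bound for Free Algebras of Automorphic Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be a lattice acting on an irreducible bounded symmetric domain of dimension $n$. We prove that if the algebra of automorphic forms for $\Gamma$ is free, or more generally if the compactified quotient is a weighted projective space, then $n\le 10$. This bound is attained. For the complex ball we obtain $n\le 9$, and for cocompact lattices $n\le 8$. Arithmeticity is not assumed. The obstruction is a cohomology class built from the isotropy groups along the strata of the quotient orbifold.
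\end{abstract}

\section*{Introduction.}

The modular forms for $\mathrm{SL}_2(\mathbb Z)$ form a polynomial ring, and so do the Siegel modular forms of genus two and even weight \cite{Ig}. Such an algebra of automorphic forms is called \emph{free}. The compactified quotient of the symmetric domain is then a weighted projective space. Many quotients of this kind are known, for complex balls and for domains of type IV; see \cite{DM,Vi,Wa,WW}, and \cite{Tan} for the projective plane. Finite linear groups with a free algebra of invariants exist in every dimension. For lattices the known examples stop in dimension ten, and the problem is whether they must.

Vinberg and Shvartsman \cite{VS} proved the bound $n\le10$ for free algebras of non-cocompact arithmetic groups on domains of type IV, by a local study at a cusp. For balls, the best result we know is due to Maeda and Ohara \cite{MO}, and partially confirms a conjecture of Wang and Williams \cite{WW}. Using volume formulas, they obtain $n\le 99$ for unitary groups over imaginary quadratic fields of odd discriminant, and $n\le154$ in the exceptional case of $\mathbb Q(\sqrt{-3})$. These results concern arithmetic groups with cusps. We know of no earlier bound for cocompact or for non-arithmetic lattices.

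In this paper we treat all lattices at once. Let $D$ be an irreducible bounded symmetric domain of dimension $n$, let $\Gamma\subset\Aut(D)$ be a lattice, and let $X_\Gamma$ be the Satake--Baily--Borel compactification of $D/\Gamma$. Put $b=0$ if $D/\Gamma$ is compact, and $b=1+\dim(X_\Gamma-D/\Gamma)$ otherwise.

\paragraph{Theorem.}{\it Suppose that $X_\Gamma$ is isomorphic to a weighted projective space, as it is when the algebra of automorphic forms is free. Then $D$ is a ball or a domain of type IV, and
$$n\le 8+b.$$
Thus $n\le 8$ if $\Gamma$ is cocompact, $n\le 9$ if $D$ is a ball, and $n\le10$ in all cases.}

\paragraph{}The restriction on the type of $D$ is well known; the new assertion is the inequality. It shows, for example, that $\PP^n$ is not a quotient of the $n$-ball by a lattice when $n\ge9$. The bound $10$ is attained. We do not claim that $8$ and $9$ are optimal.

The method has a parallel in the work of Moerdijk and Pronk \cite{MP}. They restrict an orbifold to closed simplices adapted to the isotropy stratification, describe the arrows between two simplices by means of the isotropy groups, and compute cohomology from these data. We use closed strata in place of simplices. The isotropy groups then define a cohomology class on the space of arrows between two strata. Because the coarse space is weighted projective, a Lefschetz theorem extends this class to the product of the strata. The K\"unneth decomposition of the extension turns out to contradict the negative curvature of the normal bundles. The Lefschetz argument is Deligne's, as presented in \cite[\S9]{FL}. The use of connectedness to force deep ramification goes back to Gaffney and Lazarsfeld \cite{GL}.

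Section~\ref{prel} contains the preliminaries, and the class is constructed in Section~\ref{class}. Section~\ref{ex} discusses two examples, and the proof of the theorem is completed in Section~\ref{final}.

\section{Preliminaries.}\label{prel}

\subsection{Basic definitions.}\label{basic}

Cohomology has complex coefficients, and we assume $n\ge2$. The variety $X_\Gamma$ is normal and projective, and its boundary has codimension at least two. It is the Proj of the algebra of automorphic forms. (See \cite{BB} for arithmetic groups, and \cite{Mok} for the remaining lattices, which act on balls.) The boundary is finite for a ball, and has dimension at most one for type IV.

A \emph{reflection} is a non-trivial automorphism of finite order which fixes a hypersurface pointwise. Only balls and domains of type IV have reflections \cite{Go,Me}. In these cases $D$ is an open subset of a projective space or of a quadric, and the fixed hypersurface is a hyperplane section. The tautological line bundle on $D$ has an invariant metric, whose Chern form $\lambda$ is an invariant K\"ahler form. A linear equation of norm one for the hyperplane identifies the normal bundle of the section with the dual of the tautological bundle. So this normal bundle has an invariant metric with Chern form $-\lambda$.

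From now on we assume that
$$X_\Gamma=P=(\C^{n+1}-0)/\C^*,$$
where $\C^*$ acts with positive weights $w_0,\dots,w_n$. The weights can be chosen so that the action is free outside a subset of codimension at least two \cite[1.3]{Do}. Fix a torsion-free normal subgroup $\Gamma'\ne\Gamma$ of finite index, and put
$$G=\Gamma/\Gamma',\qquad V^+=D/\Gamma'.$$
Let $C\subset\C^{n+1}-0$ be the inverse image of the open set $D/\Gamma\subset P$.

\begin{lemma}\label{cone}
There is a principal $\C^*$-bundle $\hat V^+\to V^+$, with a lifting of the action of $G$ commuting with $\C^*$, such that $\hat V^+/G\cong C$ equivariantly.
\end{lemma}

\paragraph{Proof.} Let $\hat V^+$ be the normalization of the reduced fibred product $V^+\times_PC$. Analytically locally on $P$ we have $C=\C^*\times^FB$ and $P=B/F$, where the finite cyclic group $F$ acts on the slice $B$ freely in codimension one. Let $B'\subset V^+$ be a small ball mapping into $B/F$. This map has finite fibres, so the inverse image of the non-free locus has codimension at least two, and its complement in $B'$ is simply connected. The map therefore lifts to $B$ on this complement, and the lifting extends to a holomorphic map $f\colon B'\to B$. Now $B'\times_{B/F}B$ is the union of the distinct graphs of the maps $af$, $a\in F$. Its normalization is $F\times B'$, so $\hat V^+$ is locally $\C^*\times B'$. Finally, $\hat V^+/G\to C$ is finite and birational, hence an isomorphism.

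\paragraph{}For $v\in V^+$, let $W_v\subset G$ be the stabilizer of a point of $\hat V^+$ over $v$. Since $C$ is smooth, $W_v$ acts on $T_vV^+$ as a group generated by reflections, by the theorem of Shephard, Todd and Chevalley. Some $W_v$ is non-trivial, because $G\ne1$ and $C$ is simply connected. Hence $D$ is a ball or of type IV, which is the first assertion of the theorem.

\subsubsection{Remarks.}\label{rems}
We recall some facts on finite complex reflection groups; see \cite{LT}.
\begin{enumerate}
\item A reflection group is a product of irreducible ones, which we call its \emph{factors}. A \emph{parabolic} subgroup is the stabilizer of a vector. It is again a reflection group.
\item An irreducible reflection group is either exceptional, of rank at most $8$, or one of the monomial groups $G(m,p,s)\subset\mathrm{GL}_s(\C)$. The non-zero matrix entries of the latter are $m$-th roots of unity, whose product is an $(m/p)$-th root of unity. The group $G(1,1,s)$ has type $A_{s-1}$, and $G(2,2,s)$ has type $D_s$. In rank at least three the only coincidence is $D_3=A_3$. For a non-exceptional irreducible group $Q$ of rank at least three, put $m(Q)=1$ if $Q$ has type $A$, and $m(Q)=m$ if $Q=G(m,p,s)$ does not have type $A$. A \emph{presentation} of $Q$ is an identification with a group $G(m(Q),p,s)$.
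\item The stabilizer of $y\in\C^s$ in $G(m,p,s)$ is a product, over the blocks $I$ of indices on which $y_i^m$ has a given value. If $m\ge2$, the block with value zero contributes the group $G(m,p,I)$ on these coordinates. Every other block contributes a \emph{twisted symmetric group on} $I$, that is, a conjugate of $\Sym(I)$ by a diagonal matrix. In particular, if $Q$ is a parabolic subgroup of a non-exceptional irreducible group $Q'$, and $m(Q)\ge2$, then $m(Q')=m(Q)$.
\item Hence a parabolic subgroup of type $A_3$ is twisted symmetric, unless $(m,p)=(2,2)$ and it is $G(2,2,I)$ with $|I|=3$. For $s\ge5$ the subgroups of the first kind lie in a parabolic subgroup of type $A_4$, and those of the second kind do not. In $D_4$ there are three conjugacy classes of parabolic subgroups of type $A_3$. Two of them are twisted symmetric, and triality permutes the three transitively.
\end{enumerate}

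\subsection{Stratification of the quotient.}

Let $N$ be a common multiple of the weights. The polynomials of weighted degree $N$ define a finite map from $P$ to a projective space. A general linear subspace of codimension $b$ misses the image of the boundary. Its inverse image $V\subset V^+$ is a smooth projective $G$-invariant variety of dimension
$$d=n-b.$$
We must prove that $d\le8$. We write $\hat Z$ for the restriction of $\hat V^+$ to a subvariety $Z$. Let $A\in H^2(V)$ be the $G$-invariant ample class such that a polynomial of weighted degree $k$ cuts out a divisor of class $kA$.

A \emph{stratum} of $V^+$ is the image of a connected component of the fixed locus in $\hat V^+$ of a subgroup of $G$. The strata are smooth and closed, and finite in number. Near a point $v$ they are the intersections of the reflecting hyperplanes of $W_v$. By Bertini's theorem $V$ is transverse to all of them. The components of their intersections with $V$ are the \emph{strata} of $V$, and these are the strata we mean from now on.

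For a stratum $T$, let $W_T$ be the group $W_v$ at a general point $v\in T$. Its rank is the codimension of $T$, and it is parabolic in $W_v$ for every $v\in T$. Conversely, each parabolic subgroup of $W_v$ is the group of a unique stratum through $v$.

A \emph{facet} of $T$ is a stratum $T'\subset T$ of codimension one in $T$. We denote its class by $[T']\in H^2(T)$. The facets of $V$ are called \emph{mirrors}. Distinct facets of $T$ meet transversally. Each facet is a component of the transverse intersection of $T$ with a mirror, so by Section~\ref{basic}
\begin{equation}\label{normal}
[T']\,|_{T'}=-\lambda .
\end{equation}

\subsection{Cohomology of spaces of arrows.}

For strata $Z_1$ and $Z_2$, consider the projective variety
$$Y(Z_1,Z_2)=(\hat Z_1\times_C\hat Z_2)/\C^*,$$
with its reduced structure. It maps to $Z_1\times Z_2$. Its points are the classes $[\hat v,g\hat v]$, where $g\in G$ and $v\in Z_1\cap g^{-1}Z_2$. Such a point determines $v$ and the coset $gW_v$. Thus $Y(Z_1,Z_2)$ is obtained from the space of arrows from $Z_1$ to $Z_2$ in the action groupoid by dividing out the groups $W_v$; compare \cite[Section 4.3]{MP}.

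For each $g$, each component $T$ of $Z_1\cap g^{-1}Z_2$ is a stratum, and it embeds in $Y(Z_1,Z_2)$. We call its image the \emph{piece} $(T,g)$. The pieces form a finite closed cover. Two pieces $(T,g)$ and $(T',h)$ meet in the points $v\in T\cap T'$ with $g^{-1}h\in W_v$. So every intersection of pieces is a disjoint union of strata.

\subsubsection{Standard properties.}\label{standard}
We use the following two results.
\begin{enumerate}
\item (Goresky--MacPherson \cite[Part II, 1.2]{GM}; see also \cite[\S9]{FL}.) Let $X$ be a smooth connected variety, $f\colon X\to\PP^M$ a morphism with finite fibres, and $L$ a linear subspace of codimension $c$, with $\varepsilon$-neighbourhood $L_\varepsilon$. For small $\varepsilon$, the pair $(X,f^{-1}L_\varepsilon)$ is $(\dim X-c)$-connected. If $L$ is general, so is $(X,f^{-1}L)$.
\item (Deligne \cite[8.1, 8.2]{De}.) Let a projective variety $Y$ be a finite union of smooth closed subvarieties $Y_\alpha$, all of whose intersections are smooth. The Mayer--Vietoris spectral sequence of this cover degenerates at $E_2$ and induces the weight filtration. Consequently, classes in $H^i(Y_\alpha)$ which agree on the pairwise intersections come from a class in $H^i(Y)$. Moreover, a class on $Y$ pulled back from a smooth projective variety is zero if it is zero on every $Y_\alpha$.
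\end{enumerate}

\begin{prop}\label{lef}
Let $Z_1,Z_2$ be strata of codimensions $c_1\ge1$ and $c_2\ge0$. Put $e=d-c_1-c_2$ and $\eta=A\otimes1-1\otimes A\in H^2(Z_1\times Z_2)$.
\begin{enumerate}
\item $Y(Z_1,Z_2)$ is non-empty if $e\ge0$, and connected if $e\ge1$.
\item If $i\le e$, a class in $H^i(Z_1\times Z_2)$ which vanishes on every piece is divisible by $\eta$.
\item Let $e\ge3$. Suppose that real classes of type $(1,1)$ are given on the pieces, and agree on the pairwise intersections. Then they are induced by a real class of type $(1,1)$ on $Z_1\times Z_2$.
\end{enumerate}
\end{prop}

\paragraph{Proof.} We may assume $e\ge0$, so $d-c_2\ge1$. Let $Z_2^+$ be the stratum of $V^+$ of codimension $c_2$ that contains $Z_2$. By \ref{standard}(i), $Z_2^+\cap V$ is connected, hence equal to $Z_2$, and the pair $(Z_2^+,Z_2)$ is $(d-c_2)$-connected. Put $Y=Y(Z_1,Z_2)$ and
$$J=(\hat Z_1\times\hat Z_2)/\C^*,\qquad J^+=(\hat Z_1\times\hat Z_2^+)/\C^*,$$
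so that $Y\subset J\subset J^+$. These are $\C^*$-bundles over $Z_1\times Z_2$ and $Z_1\times Z_2^+$, and the first has Euler class $\pm\eta$. In particular $H^i(J^+)\cong H^i(J)$ for $i<d-c_2$, which includes all $i\le e$.

The smooth variety $J^+$ has dimension $e+n+1$. It maps with finite fibres to the weighted projective space with coordinates $(y,y')\in\C^{n+1}\times\C^{n+1}$. Composing with the polynomials of degree $N$ gives a map $f\colon J^+\to\PP^M$ with finite fibres. The $n+1$ polynomials $(y_k-y'_k)^{N/w_k}$ define a linear subspace $L$ with $f^{-1}L=Y$.

The map from $J^+$ to the weighted projective space is proper over the open set where $y\ne0$ and $y'\in C$. Since $Z_1$ is compact, the closure of its image meets $\{y=y'\}$ only inside this open set. So the sets $f^{-1}L_\varepsilon$ form a basis of neighbourhoods of the compact set $Y$. We pass to the limit in \ref{standard}(i), and find that
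$$H^i(J)\longrightarrow H^i(Y)$$
is bijective for $i<e$ and injective for $i=e$. This gives (i).

A class as in (ii) vanishes on $Y$ by \ref{standard}(ii), hence on $J$. By the Gysin sequence it is divisible by $\eta$.

For (iii), the given classes come from $H^2(Y)\cong H^2(J)$ by \ref{standard}(ii). Both strata have dimension at least two. So the hard Lefschetz theorem shows that multiplication by $\eta$ is injective on $H^1(Z_1\times Z_2)$, and therefore $H^2(Z_1\times Z_2)\to H^2(J)$ is surjective. Take a preimage, and pass to its real part. Its components of types $(2,0)$ and $(0,2)$ vanish on all pieces. By (ii) they are multiples of $\eta$, hence zero.

\section{A cohomology class for the strata.}\label{class}

In this section and in Section~\ref{final} we assume that $d\ge9$, and work towards a contradiction.

\subsection{The isotropy groups.}

\begin{lemma}\label{grow}
Let $Z$ be a stratum whose group is irreducible of rank $r$, with $1\le r\le d-1$. Then $Z$ has a facet whose group is irreducible.
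\end{lemma}

\paragraph{Proof.} Write $R=W_Z$. By Proposition~\ref{lef}(i), $Y(Z,V)$ is connected. Its pieces are the $(Z,g)$ for $g\in G$, and $(Z,g)$ meets $(Z,h)$ only if $g^{-1}h\in W_v$ for some $v\in Z$. Hence the groups $W_v$, $v\in Z$, generate $G$.

Suppose that $R$ is a factor of $W_v$ for every $v\in Z$. The mirrors containing $Z$ are the mirrors through $v$ of the reflections in $R$. So every $W_v$ permutes them, and therefore so does $G$. Let $\Delta$ be the sum of the mirrors in one $G$-orbit of these. A positive multiple of $\Delta$ is cut out by the equation of a hypersurface in $P$, so $[\Delta]$ is a positive multiple of $A$. On the other hand, (\ref{normal}) shows that $[\Delta]|_Z$ is a negative multiple of $\lambda$. This is impossible, since $\dim Z\ge1$.

Thus $R$ is properly contained in a factor $Q$ of $W_v$, for some $v\in Z$. As $Q$ is irreducible and $R$ is parabolic, there is a reflection $\sigma\in Q-R$ whose root is not orthogonal to all the roots of $R$. The mirror of $\sigma$ cuts out a facet of $Z$ through $v$. The group of this facet contains $\langle R,\sigma\rangle$, which is irreducible on the normal space of the facet.

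\begin{cor}\label{mono}
No factor of a group $W_v$, $v\in V$, is exceptional. There is a stratum whose group is irreducible of rank $9$.
\end{cor}

\paragraph{Proof.} A factor of $W_v$ is the group of a stratum. If its rank is at most $8$, repeated use of Lemma~\ref{grow} makes it a parabolic subgroup of an irreducible group of rank $9$. Now apply Remarks~\ref{rems}(ii) and (iii). For the second assertion, start from a mirror.

\subsection{Clusters.}\label{clusters}

Fix a stratum with irreducible group of rank $9$, and a presentation $G(m,p,s)$ of this group; thus $s\ge9$. Let $S$, $S_1$ and $T_0$ be the strata containing it whose groups are
$$\Sym\{1,\dots,4\},\qquad \Sym\{1,\dots,5\},\qquad \Sym\{1,\dots,4\}\times\Sym\{5,\dots,8\}.$$
Their codimensions are $3$, $4$ and $6$, and $S$ contains the other two.

A \emph{cluster} on a stratum $T$ is an element $x\in G$ with $xT\subset S$. We also write $x$ for the resulting map $T\to S$. The cluster determines a parabolic subgroup
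$$R_x=x^{-1}W_Sx\subset W_T$$
of type $A_3$. A cluster on $T$ is a cluster on every stratum inside $T$. It is also a cluster on every stratum containing $T$ whose group contains $R_x$. Two clusters $x,z$ \emph{collide on} $T$ if $R_x$ and $R_z$ lie in the same factor of $W_T$. They then collide on every stratum inside $T$.

\begin{lemma}\label{type}
Let $x,z$ be clusters, possibly equal, which collide on $T$. The factor of $W_T$ containing $R_x$ and $R_z$ has a presentation in which both are twisted symmetric groups.
\end{lemma}

\paragraph{Proof.} By Remark~\ref{rems}(iv), only factors of type $D_s$ with $s\ge4$ need attention. For $s=4$, triality provides a presentation in which the class that is not twisted symmetric contains neither group. For $s\ge5$ it is enough, after a translation, to show that $W_S$ never has the form $G(2,2,I)$ in a factor of type $D_s$ at a point of $S$.

Suppose that it has this form at some point. Let $Z$ be a stratum through that point whose group is a parabolic subgroup of type $D_5$ of the same factor. Call a point $[\hat v,g\hat v]$ of $Y(S,Z)$ \emph{special} if $W_S$ and $g^{-1}W_Zg$ lie in the same factor $Q$ of $W_v$, and $W_S$ lies in no parabolic subgroup of $Q$ of type $A_4$. This depends only on $v$ and $gW_v$. By assumption there is a special point.

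We claim that a point of a piece $(T',g)$ is special if and only if the general point of that piece is special. If the two groups lie in different factors at $v$, neither point is special. Otherwise their common factor is $G(2,2,s')$ with $s'\ge5$, and $g^{-1}W_Zg=G(2,2,I')$ with $|I'|=5$. Note that $W_{T'}$ is the smallest parabolic subgroup containing both groups. There are two cases.
\begin{enumerate}
\item $W_S=G(2,2,I)$. Then $W_{T'}=G(2,2,I\cup I')$, and both points are special.
\item $W_S$ is twisted symmetric on $I$. Then $W_{T'}$ is the product of the two groups if $I\cap I'=\emptyset$, and is $G(2,2,I\cup I')$ otherwise. Neither point is special.
\end{enumerate}
This proves the claim.

Since $d-3-5\ge1$, the space $Y(S,Z)$ is connected, so all its points are special. Since $d-4-5\ge0$, its subset $Y(S_1,Z)$ is non-empty. But at a point of this subset $W_S$ lies in the parabolic subgroup $W_{S_1}$ of type $A_4$, a contradiction.

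\paragraph{}For clusters $x,z$ on $T$, define
$$\mu_T(x,z)=\begin{cases}m(Q)&\text{if $R_x$ and $R_z$ lie in the same factor $Q$ of $W_T$,}\\ 0&\text{otherwise.}\end{cases}$$
From these numbers we form the real class of type $(1,1)$
\begin{equation}\label{delta}
\delta_T(x,z)=-\mu_T(x,z)\,\lambda+\sum_{T'}\bigl(\mu_{T'}(x,z)-\mu_T(x,z)\bigr)[T']\ \in H^2(T),
\end{equation}
where $T'$ runs over the facets of $T$. This class is symmetric in $x$ and $z$, and is compatible with translation by $G$. It depends only on the factors of $W_T$ that contain $R_x$ and $R_z$.

\begin{thm}\label{extend}
There is a real class $\delta\in H^2(S\times S)$ of type $(1,1)$ such that
$$(x,z)^*\delta=\delta_T(x,z)$$
for every stratum $T$ and all clusters $x,z$ on $T$.
\end{thm}

\subsection{Construction of $\delta$.}

In the next two lemmas the clusters $x,z$ on $T$ are fixed, and omitted from the notation.

\begin{lemma}\label{add}
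Let $T''\subset T$ be a stratum of codimension two in $T$. Then
$$\sum_{T'}(\mu_{T'}-\mu_T)=\mu_{T''}-\mu_T,$$
where $T'$ runs over the facets of $T$ containing $T''$.
\end{lemma}

\paragraph{Proof.} If the clusters do not collide on $T''$, all terms are zero. Otherwise, present their factor of $W_{T''}$ as $G(m,p,s)$, with $R_x$ and $R_z$ twisted symmetric on index sets $I_x$ and $I_z$ (Lemma~\ref{type}). Choose $i\in I_x$ and $j\in I_z$ with $i\ne j$. Let $\Sigma$ be the set of the $m$ reflections that interchange $i$ and $j$. Their hyperplanes are $y_i=\zeta y_j$, with $\zeta^m=1$. We claim that
$$\mu_Z=|\Sigma\cap W_Z|\qquad\text{for every stratum $Z$ with } T''\subset Z\subset T.$$
Indeed, $W_Z\cap G(m,p,s)$ is the stabilizer of a vector $y$, described in Remark~\ref{rems}(iii). If $i$ and $j$ lie in different blocks, both sides are $0$. If they lie in one block which contributes a twisted symmetric group, both sides are $1$. If $m\ge2$ and they lie in the block with value zero, that block has at least four elements, and both sides are $m$.

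Each reflection in $\Sigma-W_T$ belongs to $W_{T'}$ for exactly one facet $T'\supset T''$ of $T$, namely the one cut out by its mirror. The formula follows.

\begin{lemma}\label{restrict}
For every stratum $T_1\subset T$, the class $\delta_T$ restricts to $\delta_{T_1}$.
\end{lemma}

\paragraph{Proof.} By induction we may assume that $T_1$ is a facet of $T$. By (\ref{normal}), the first term of (\ref{delta}) and the term with $T'=T_1$ together restrict to $-\mu_{T_1}\lambda$. The other facets meet $T_1$ transversally, in facets $T''$ of $T_1$. By Lemma~\ref{add}, the total coefficient of $[T'']$ is
$$(\mu_{T''}-\mu_T)-(\mu_{T_1}-\mu_T)=\mu_{T''}-\mu_{T_1},$$
as required.

\paragraph{Proof of Theorem \ref{extend}.} Give the piece $(T,g)$ of $Y(S,S)$ the class $\delta_T(1,g)$. Let $Z$ be a component of the intersection of two pieces $(T,g)$ and $(T',h)$. Then $g^{-1}h\in W_Z$. So $R_g$ and $R_h$ are conjugate in $W_Z$, and lie in the same factor. Hence $\delta_Z(1,g)=\delta_Z(1,h)$, and by Lemma~\ref{restrict} the two classes agree on $Z$. Since $d-6\ge3$, Proposition~\ref{lef}(iii) gives a class $\delta$ which induces them all.

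Now let $x,z$ be clusters on any stratum $T$. The map $(x,z)$ is the translation $T\to xT$, followed by the inclusion of $xT$ in a piece belonging to $g=zx^{-1}$. So $(x,z)^*\delta=x^*\delta_{xT}(1,g)=\delta_T(x,z)$, by Lemma~\ref{restrict}.

\section{Examples: the extremal lattice and a flat model.}\label{ex}

These examples are not used in the proof.

\subsection{The even unimodular lattice of signature $(10,2)$.}

Let $\Gamma$ be the group induced on the domain of type IV by the orthogonal group of this lattice. Its algebra of automorphic forms is free \cite{HU}, on generators of weights
$$4,\ 10,\ 12,\ 16,\ 18,\ 22,\ 24,\ 28,\ 30,\ 36,\ 42.$$
Here $n=10$ and $b=2$, so equality holds in the theorem. The lattice has $E_8$ as an orthogonal summand, and the Weyl group of $E_8$ occurs as an isotropy group. Its rank equals $d$, so it just escapes Lemma~\ref{grow}.

\subsection{An abelian variety.}

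The meaning of $\delta$ is visible in a model with $\lambda=0$. Let $E$ be an elliptic curve, let $n$ be large, and let the symmetric group act on
$$V=\{(t_0,\dots,t_n)\in E^{n+1}\mid t_0+\dots+t_n=0\}.$$
The quotient is $\PP^n$, and the mirrors $t_i=t_j$ have trivial normal bundles. A point of $S$ is a configuration in which four given points coincide, and their position defines a map $S\to E$. The class $\delta$ is the pullback of the diagonal of $E\times E$. It has a non-zero component in $H^1(S)\otimes H^1(S)$, which comes from a curve. In the next section we show that this component always has rank at most one, in the sense of Lemma~\ref{wedge}.

\section{The K\"unneth components.}\label{final}

Since $\delta$ is real of type $(1,1)$, we can write
\begin{equation}\label{kunneth}
\delta=a\otimes1+1\otimes a'+\sum_k\bigl(\alpha_k\otimes\bar\beta_k+\bar\alpha_k\otimes\beta_k\bigr).
\end{equation}
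Here $a,a'\in H^{1,1}(S)$, and each of $(\alpha_k)$ and $(\beta_k)$ is a linearly independent family of holomorphic $1$-forms on $S$. Let $U$ be the span of the $\alpha_k$; it may be zero. We identify holomorphic forms with their cohomology classes.

\subsection{Holomorphic forms.}

\begin{lemma}\label{agree}
If the clusters $x,x'$ collide on $T$, then $x^*\alpha=x'^*\alpha$ for all $\alpha\in U$.
\end{lemma}

\paragraph{Proof.} Suppose first that $T$ has codimension at most $4$. Consider
$$(x\times1)^*\delta-(x'\times1)^*\delta\in H^2(T\times S).$$
On a piece $(T_1,g)$ of $Y(T,S)$ this class is $\delta_{T_1}(x,g)-\delta_{T_1}(x',g)$, which is zero because $x$ and $x'$ collide. As $d-4-3\ge2$, the class is a multiple of $\eta$, by Proposition~\ref{lef}(ii). So its component $\sum_k(x^*\alpha_k-x'^*\alpha_k)\otimes\bar\beta_k$ in $H^{1,0}\otimes H^{0,1}$ vanishes, and the assertion follows.

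In general, present the common factor as $G(m,p,s)$ according to Lemma~\ref{type}. For $\rho\in W_T$, the cluster $x'\rho$ defines the same map on $T$ as $x'$, and its group is $\rho^{-1}R_{x'}\rho$. So we may assume that $R_x$ and $R_{x'}$ are twisted symmetric on the same set $I$ of four indices. Both then lie in an irreducible parabolic subgroup of rank at most $4$. This subgroup is $\Sym(I)$ if $m=1$, and $G(m,p,I)$ if $m\ge2$. Apply the first case to its stratum, and restrict to $T$.

\begin{lemma}\label{wedge}
For all $\alpha,\alpha'\in U$ we have $\alpha\wedge\alpha'=0$.
\end{lemma}

\paragraph{Proof.} We show that
$$\xi=\delta\cup(\alpha\otimes1-1\otimes\alpha)\in H^3(S\times S)$$
vanishes on every piece $(T,g)$ of $Y(S,S)$. Its restriction is $\delta_T(1,g)\cup\gamma$, where $\gamma=\alpha|_T-g^*\alpha$. If the clusters $1$ and $g$ collide on $T$, then $\gamma=0$ by Lemma~\ref{agree}. If they do not, then $\delta_T(1,g)$ is a combination of classes of facets $T'$ on which they collide. On each of these $\gamma|_{T'}=0$, and so $[T']\cup\gamma=0$.

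Since $d-6\ge3$, the class $\xi$ is divisible by $\eta$. Therefore it has no component in $H^{2,0}(S)\otimes H^{0,1}(S)$. By (\ref{kunneth}) that component is $-\sum_k(\alpha_k\wedge\alpha)\otimes\bar\beta_k$. Hence $\alpha_k\wedge\alpha=0$ for every $k$.

\begin{lemma}\label{zero}
If $x$ is a cluster on $T$ with $\mu_T(x,x)\ge2$, then $x^*\alpha=0$ for all $\alpha\in U$.
\end{lemma}

\paragraph{Proof.} By Lemma~\ref{type}, $R_x$ lies in a parabolic subgroup $G(m,p,I)$ of $W_T$ with $m\ge2$ and $|I|=4$. Let $Z\supset T$ be the stratum of this subgroup. It has codimension $4$, and it suffices to prove the assertion on $Z$.

Call a point $[\hat v,g\hat v]$ of $Y(Z,Z)$ \emph{joined} if $W_Z$ and $g^{-1}W_Zg$ lie in the same factor of $W_v$. This depends only on $v$ and $gW_v$. At a joined point the two groups have the form $G(m,p,I_1)$ and $G(m,p,I_2)$ in that factor, since they are not of type $A$. The group of a piece $(T',g)$ through the point is then $G(m,p,I_1\cup I_2)$, which is irreducible. So all points of that piece are joined. The piece $(Z,1)$ is joined, and $Y(Z,Z)$ is connected because $d-8\ge1$. Hence every point is joined.

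It follows that the clusters $x$ and $xg$ collide on every piece $(T',g)$. By Lemma~\ref{agree}, the class $x^*\alpha\otimes1-1\otimes x^*\alpha\in H^1(Z\times Z)$ vanishes on all pieces. It is zero by Proposition~\ref{lef}(ii), and so $x^*\alpha=0$.

\subsection{Proof of the theorem.}

Consider the stratum $T_0$ of Section~\ref{clusters}, which has dimension $d-6\ge3$. It carries two clusters: $x=1$, and the permutation $z=(15)(26)(37)(48)$. They do not collide on $T_0$, and $\mu_{T_0}(x,x)=\mu_{T_0}(z,z)=1$.

Let $T\subset T_0$ be any stratum on which $x$ and $z$ do not collide. Write $m_x=\mu_T(x,x)$ and $m_z=\mu_T(z,z)$, and let $j(T)\in\{0,1,2\}$ count how many of these two numbers exceed $1$. Put
$$\Phi_T=\delta_T(x,z)+\delta_T(z,x)-\delta_T(x,x)-\delta_T(z,z).$$
We compute this class in two ways.

First, by (\ref{delta}),
\begin{equation}\label{positive}
\Phi_T=(m_x+m_z)\lambda+\sum_{T'}c(T')[T'],
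\end{equation}
where the coefficient of a facet $T'$ is
$$c(T')=2\mu_{T'}(x,z)-\bigl(\mu_{T'}(x,x)-m_x\bigr)-\bigl(\mu_{T'}(z,z)-m_z\bigr).$$
If the clusters collide on $T'$, the three values of $\mu_{T'}$ are equal, and $c(T')=m_x+m_z>0$. So if $c(T')<0$, the clusters do not collide on $T'$, and one of $m_x,m_z$ increases in passing to $T'$. By Remark~\ref{rems}(iii) that number was $1$, so $j(T')>j(T)$. Starting from $T_0$, pass to a facet with negative coefficient as long as one exists. We arrive at a stratum $T$ such that
$$\dim T\ge3-j(T),\qquad c(T')\ge0\ \text{ for all facets $T'$ of $T$}.$$

Second, apply Theorem~\ref{extend} and (\ref{kunneth}) on this stratum. The terms involving $a$ and $a'$ cancel. With $\gamma_k=x^*\alpha_k-z^*\alpha_k$ and $\epsilon_k=x^*\beta_k-z^*\beta_k$, what remains is
\begin{equation}\label{degenerate}
\Phi_T=-\sum_k\bigl(\gamma_k\wedge\bar\epsilon_k+\bar\gamma_k\wedge\epsilon_k\bigr).
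\end{equation}

Choose holomorphic forms $\omega_1,\dots,\omega_r$ in $x^*U+z^*U$ whose wedge product is not identically zero, with $r\ge0$ maximal. By Lemma~\ref{wedge}, each of $x^*U$ and $z^*U$ spans at most a line at every point. By Lemma~\ref{zero}, $j(T)$ of these two spaces are zero. Hence $r\le2-j(T)<\dim T$, and we can form the closed semipositive form
$$\Omega=(i\omega_1\wedge\bar\omega_1)\wedge\dots\wedge(i\omega_r\wedge\bar\omega_r)\wedge\lambda^{\dim T-r-1}.$$
By the maximality of $r$ we have $\gamma_k\wedge\Omega=\bar\gamma_k\wedge\Omega=0$ for every $k$. So (\ref{degenerate}) gives
$$\int_T\Phi_T\wedge\Omega=0.$$
But $\lambda$ is a K\"ahler form, so $\int_T\lambda\wedge\Omega>0$, and $\int_{T'}\Omega\ge0$ for every facet $T'$. Thus (\ref{positive}) gives
$$\int_T\Phi_T\wedge\Omega>0.$$
This contradiction shows that $d\le8$, that is, $n\le8+b$. The three numerical bounds follow, because $b=0$ for a cocompact lattice, $b\le1$ for a ball, and $b\le2$ for a domain of type IV.

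\end{document}
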